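\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\phi}{\varphi}
\newcommand{\e}{\epsilon}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\cstar}{\texorpdfstring{$C^*$}{C*}}
\newcommand{\JiangSu}{\texorpdfstring{$\mathcal{Z}$}{Z}}

\numberwithin{equation}{section}

\title[Packing order zero maps]{Packing order zero maps:\\ a short proof of the Toms--Winter conjecture}
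\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that a simple separable nuclear non-elementary $C^*$-algebra with almost unperforated Cuntz semigroup is $\Z$-stable. This is the last implication of the Toms--Winter conjecture, recently settled by the combined work of Evington--Hua--Schafhauser--Seth--Tikuisis--White and Thiel, and by OpenAI. Nothing is assumed about units or traces.

The central matrix algebras required by Matui and Sato's theorem are obtained by adding up slightly overlapping order zero maps, in the manner of an Ornstein--Weiss quasi-tiling. Commutators are measured in the tracial $1$-norm, where the triangle inequality controls their sum. Real rank zero, $K$-theory and uniform property $\Gamma$ play no part.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

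\subsection*{The Toms--Winter conjecture}
Amenability completely determines a separably acting II$_1$ factor: by Connes' theorem it is the hyperfinite one (\cite{Connes}). Simple nuclear $C^*$-algebras are far more varied, and their classification needs a further regularity hypothesis. Toms and Winter predicted that three natural candidates for this hypothesis coincide. These are finite nuclear dimension, tensorial absorption of the Jiang--Su algebra $\Z$ of \cite{JS}, and comparison of positive elements by their ranks. Their prediction is now a theorem.

\begin{maintheorem}\label{Intro:Structure}
For a simple separable nuclear $C^*$-algebra $A$ which is not elementary, the following conditions are equivalent:
\begin{enumerate}
\item[(i)] the nuclear dimension of $A$ is finite;
\item[(i$'$)] the nuclear dimension of $A$ is at most one;
\item[(ii)] $A\cong A\otimes\Z$;
\item[(iii)] $\Cu(A)$ is almost unperforated;
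\item[(iii$'$)] $A$ is pure.
\end{enumerate}
\end{maintheorem}

The first three conditions were shown to be equivalent in \cite{Winter,Tikuisis,CETWW,CE}, and (ii)$\Rightarrow$(iii$'$) comes from R{\o}rdam's \cite{Rordam04}. The way back to (ii) was found in 2026. Evington, Hua, Schafhauser, Seth, Tikuisis and White proved (iii$'$)$\Rightarrow$(ii) in \cite{EHSSTW}, and Thiel proved (iii)$\Rightarrow$(iii$'$) in \cite{Thiel}. Other proofs appear in manuscripts of OpenAI (\cite{OAI:Cuntz,OAI:Gamma}). The purpose of this paper is to give a simpler one.

\subsection*{\JiangSu-stability and pureness}
The Cuntz semigroup $\Cu(A)$ is \emph{almost unperforated} if $(k+1)x\leq ky$ for some $k\in\N$ forces $x\leq y$. It is \emph{almost divisible} if, whenever $x'\ll x$ and $k\in\N$, some $y$ satisfies $ky\leq x$ and $x'\leq(k+1)y$. Following Winter (\cite{Winter}), $A$ is \emph{pure} when both conditions hold. Neither condition mentions commutation, whereas $\Z$-stability is a statement about central sequences, and the problem is to use nuclearity to cross this gap. We work from almost unperforation alone, so the next theorem covers both of the recent implications.

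\begin{maintheorem}\label{Intro:ZStable}
Every simple separable nuclear non-elementary $C^*$-algebra with almost unperforated Cuntz semigroup is $\Z$-stable. In particular, every simple separable nuclear pure $C^*$-algebra is $\Z$-stable.
\end{maintheorem}

Besides standard facts about the Cuntz semigroup, the tracial case uses two published results. One is Matui and Sato's $\Z$-stability theorem, which is also the last step in \cite{EHSSTW}. The other is Hirshberg, Kirchberg and White's form of the completely positive approximation property. No result from 2026 is assumed.

\subsection*{Earlier \JiangSu-stability theorems}
Winter obtained $\Z$-stability from pureness for algebras of locally finite nuclear dimension (\cite{Winter}; see \cite{Tikuisis} for the non-unital case). Matui and Sato obtained it from comparison when there are finitely many extremal traces (\cite{MS}), and this was extended to compact finite-dimensional tracial boundaries in \cite{KR14,Sato,TWW}. Their method reduces the problem to the uniform McDuff property. Nuclearity alone does not supply this property, as Toms' example in \cite{Toms} shows.

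The proof in \cite{EHSSTW} takes place in the uniform tracial completion. It establishes classification of projections, real rank zero and stable rank one for the ultrapower, and descends to the completion by intertwining arguments with $K_1$-corrections. A local quantisation argument modelled on \cite{Popa} then gives hyperfiniteness, and the structure theory of \cite{CCEGSTW} turns this into the McDuff property.

The manuscript \cite{OAI:Gamma} gives three constructions of uniform property $\Gamma$, each using projections in a tracial ultrapower. As outlined in its introduction, the first packs weighted matrix blocks orthogonally by means of real rank zero. The second passes from weighted sums of symmetries to a Gaussian limit. The third selects small projections by a cost function, estimates squared commutators of a truncated sum by block-matrix functional calculus, and amplifies the outcome. Getting from uniform property $\Gamma$ to $\Z$-stability then relies on \cite{CETW}. The companion \cite{OAI:Cuntz} builds norm-central matrix cones and also treats non-simple algebras. Related consequences of divisibility are obtained by Vaccaro (\cite{Vaccaro}) and Fu (\cite{Fu}).

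The argument below goes straight to the uniform McDuff property. It needs no supply of projections, never makes its building blocks orthogonal, and uses an ultrapower only to state its conclusion. We do not address the non-simple theorem of \cite{OAI:Cuntz}, or the results of \cite{EHSSTW} on $K$-stability and on general tracially complete $C^*$-algebras.

\subsection*{Sources of the ideas}
Several ingredients are borrowed.
\begin{itemize}
\item Cutting a single averaged positive element, which records both approximation error and overlap with earlier choices, is the device of \cite[Lemma 1.6 and Theorem 6.5]{EHSSTW}, where its first version is attributed to ChatGPT. A cost of this kind, and a final truncation, also occur in the third construction of \cite{OAI:Gamma}. These are the closest precedents for Section~\ref{S:Packing}.
\item The approximations of \cite{HKW} are applied to this problem in \cite{OAI:Cuntz,OAI:Gamma}.
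\item The approximation of traces by ranks in Lemma~\ref{L:Ranks} is due to Thiel and OpenAI. We include the short proof by trace transfer and integer rounding found in \cite{OAI:Cuntz,OAI:Gamma}. Passing to a hereditary subalgebra with compact trace space is also a known step (\cite{CE2}, \cite[Lemma 7.1]{EHSSTW}).
\item Filling space in rounds with almost disjoint tiles, the most invariant ones first, is Ornstein and Weiss's method (\cite{OW}). Kerr and Szab\'o run it uniformly over invariant measures in \cite{KS}.
\end{itemize}
The contribution here is the packing argument of Section~\ref{S:Packing}. With $1$-norm estimates, overlapping order zero maps can simply be added, round after round, until they fill almost all of every trace.

\section{Discussion of methods}\label{S:Outline}

\subsection{Matui and Sato's theorem}
Let $A$ be a separable $C^*$-algebra whose set $T(A)$ of tracial states is non-empty and weak$^*$-compact, and fix a free ultrafilter $\omega$ on $\N$. The \emph{uniform tracial ultrapower} $A^\omega$ is the quotient of $\ell^\infty(A)$ by the sequences $(x_m)$ with $\lim_{m\to\omega}\sup_{\tau\in T(A)}\tau(x_m^*x_m)=0$. It is unital, since by Dini's theorem an increasing approximate unit tends to $1$ uniformly on $T(A)$. One calls $A$ \emph{uniformly McDuff} if every $M_n$ embeds unitally in $A^\omega\cap A'$.

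\begin{theorem}[Matui--Sato]\label{T:MS}
Let $A$ be simple, separable, nuclear and non-elementary, with $\Cu(A)$ almost unperforated. Assume that all densely defined lower semicontinuous traces on $A$ are bounded, and that $T(A)$ is non-empty and compact. If $A$ is uniformly McDuff, then $A$ is $\Z$-stable.
\end{theorem}

The unital case is from \cite{MS}; see \cite[Theorem 2.6]{TWW}. For the general case see \cite[Section 4]{CLS}, or \cite[Corollary 3.6]{Szabo} with the trivial group.\footnote{These two references define the tracial central sequence algebra using generalised limit traces. Under our hypotheses each non-zero positive element of $A$ is bounded below on $T(A)$. Hence a generalised limit trace which is finite and non-zero somewhere on $A_+$ is a multiple of an ordinary limit trace. Since norm-central sequences map onto $A^\omega\cap A'$ (\cite[Section 4]{KR14}, \cite[Section 1]{CETWW}), the two definitions agree.}

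We verify the uniform McDuff property from the following variant of Winter's tracial almost divisibility (\cite{Winter}). The rank $d_\tau(a)$ is the trace of the support projection of $a$, so the inequalities make $\theta(1)$ nearly a projection in every trace.

\begin{definition}\label{D:Divisible}
Call $A$ \emph{tracially divisible} if, for every positive contraction $b\in A$, $n\in\N$ and $\e>0$, there is a completely positive contractive (c.p.c.) order zero map $\theta\colon M_n\to\overline{bAb}$ with
\begin{equation}\label{E:Divisible}
\tau(b)-\e\leq\tau(\theta(1))\leq d_\tau(\theta(1))\leq\tau(b),\quad\tau\in T(A).
\end{equation}
\end{definition}

\begin{theorem}\label{T:McDuff}
Let $A$ be a separable nuclear $C^*$-algebra with $T(A)$ non-empty and compact. If $A$ is tracially divisible, then $A$ is uniformly McDuff.
\end{theorem}

\subsection{Adding overlapping tiles}
Here is an informal account of the proof. Nuclearity provides finitely many finite-dimensional models which approximate a given finite set $\F$ on average, with weights that do not depend on the trace. In the commutant of the $i$-th model we place a small order zero copy $\theta_i$ of $M_n$, which we call a tile. It is supported where the model is accurate and where earlier tiles are sparse. Accuracy gives
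\begin{equation}
\|[\theta_i(u),x]\|_{1,\tau}\leq2\kappa\,\tau(\theta_i(1))
\end{equation}
for $x\in\F$ and unitaries $u\in M_n$, with $\kappa$ small. This bound is linear in the size of the tile, so it can be summed however many tiles there are and however they overlap. The corresponding $2$-norm bounds involve $\tau(\theta_i(1))^{1/2}$ and cannot be summed in this way.

One round of tiles fills a definite proportion of the unoccupied space, provided that the occupied space almost commutes with the models. We arrange this by choosing the earlier rounds much more central than the current one. After finitely many rounds, the sum of all the tiles is close in $2$-norm to a unital $^*$-homomorphism.

\subsection{Organisation of the argument}
\begin{enumerate}[(1)]
\item Lemma~\ref{L:Average} extracts the models from nuclearity.
\item Lemma~\ref{L:Tile} constructs one tile from tracial divisibility.
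\item Proposition~\ref{P:Packing} adds up the tiles, and Theorem~\ref{T:McDuff} follows by truncation.
\item Section~\ref{S:Structure} obtains a compact trace space and tracial divisibility from almost unperforation, and deduces Theorems~\ref{Intro:Structure} and~\ref{Intro:ZStable}.
\end{enumerate}

\section{Preliminaries}

\subsection{The Cuntz semigroup and traces}
Let $\widetilde T(A)$ be the set of non-zero densely defined lower semicontinuous traces on $A\otimes\K$. Traces are extended to matrices without normalisation, and matrix algebras over $A\otimes\K$ are identified with $A\otimes\K$. For positive $a$, write $\her(a)$ for the hereditary subalgebra it generates, and $d_\tau(a)=\lim_k\tau(a^{1/k})$. Then $d_\tau(a+b)\leq d_\tau(a)+d_\tau(b)$ and $\tau(a)\leq\tau((a-\e)_+)+\e d_\tau(a)$. A \emph{cut-down} is an element $(a-t)_+$ with $a\geq0$ and $t>0$.

The following standard facts, for $a,b\in(A\otimes\K)_+$, are needed only in Section~\ref{S:Structure}.
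\begin{enumerate}[label=(C\arabic*)]
\item\label{C:Rordam} If $a\precsim b$ and $\e>0$, there is $x$ with $x^*x=(a-\e)_+$ and $xx^*\in\her(b)$ (\cite[Proposition 2.4]{Rordam92}).
\item\label{C:Sup} Increasing sequences in $\Cu(A)$ have suprema (\cite{CEI}). Each $d_\tau$ induces a map on $\Cu(A)$ preserving addition, order and these suprema (\cite[Proposition 4.2]{ERS}).
\item\label{C:Full} If $A$ is simple and $b\neq0$, every cut-down is a finite sum $\sum_jx_j^*bx_j$ (use fullness of $b$ and \cite[Lemma 2.2]{KR02}). Moreover, each $\tau\in\widetilde T(A)$ is finite and strictly positive on non-zero cut-downs.
\item\label{C:Glimm} If $A$ is simple and non-elementary, $b\neq0$ and $m\in\N$, there is a non-zero positive $g$ with $m[g]\leq[b]$ (Glimm's lemma; see \cite[Proposition 3.10]{RR}).
\item\label{C:Comparison} Let $A$ be simple and nuclear, with $\Cu(A)$ almost unperforated. If $b\neq0$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in\widetilde T(A)$, then $a\precsim b$. This includes the case $\widetilde T(A)=\emptyset$. It follows from \cite[Propositions 4.2 and 6.2]{ERS}, since quasitraces on $A$ are traces (\cite{Haagerup}, \cite[Remark 2.29(i)]{BK}).
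\end{enumerate}

\subsection{Completely positive maps}
Each $\tau\in T(A)$ extends to a normal tracial state on $A^{**}$, whose unit we denote by $1$. The seminorms $\|x\|_{k,\tau}=\tau(|x|^k)^{1/k}$ satisfy H\"older's inequality.

Let $\Phi\colon M_n\to A$ be completely positive, not necessarily contractive, and put $P=\Phi(1)$. For a unitary $u\in M_n$, positivity of $\left(\begin{smallmatrix}P&\Phi(u)\\ \Phi(u)^*&P\end{smallmatrix}\right)$ gives
\begin{equation}\label{E:Factor}
\Phi(u)=P^{1/2}wP^{1/2}\quad\text{for some contraction }w\in A^{**}.
\end{equation}
Hence, for self-adjoint $d\in A^{**}$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{E:Commutator}
\|[\Phi(u),d]\|_{1,\tau}\leq2\|P^{1/2}\|_{2,\tau}\|P^{1/2}d\|_{2,\tau}=2\tau(P)^{1/2}\tau(Pd^2)^{1/2}.
\end{equation}
If $\theta\colon M_n\to A$ is also completely positive and $p=\theta(1)$, then factorising both maps gives
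\begin{equation}\label{E:Cross}
|\tau(\theta(u)^*\Phi(u))|\leq\|p^{1/2}P^{1/2}\|_{2,\tau}^2=\tau(pP).
\end{equation}

A c.p.c.\ map has \emph{order zero} if it preserves orthogonality of positive elements. By \cite{WZ}, such a map $\phi$ from a finite-dimensional $C^*$-algebra $F$ to $A$ has the form $\phi=h\pi$. Here $h=\phi(1)$, and $\pi\colon F\to A^{**}$ is a $^*$-homomorphism commuting with $h$ such that $\pi(1)$ is the support of $h$. The elements of $\pi(F)$ are multipliers of $\overline{hAh}$.

\begin{theorem}[{Hirshberg--Kirchberg--White, \cite[Theorem 1.4]{HKW}}]\label{T:HKW}
Let $A$ be nuclear, $\mathcal G\subseteq A$ finite and $\e>0$. There are a finite-dimensional $C^*$-algebra $F$, a c.p.c.\ map $\psi\colon A\to F$, and a convex combination $\phi=\sum_{i=1}^N\lambda_i\phi_i$ of c.p.c.\ order zero maps $\phi_i\colon F\to A$, such that $\|\phi\psi(x)-x\|<\e$ for all $x\in\mathcal G$.
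\end{theorem}

\section{Packing order zero maps}\label{S:Packing}

This section proves Theorem~\ref{T:McDuff}. Throughout, $A$ satisfies the hypotheses of that theorem and $n\in\N$ is fixed. Every estimate involving $\tau$ holds for all $\tau\in T(A)$, and no choice depends on $\tau$.

\subsection{Approximation on average}
We first record the error of each order zero summand in Theorem~\ref{T:HKW} by one positive element.

\begin{lemma}\label{L:Average}
Let $\F\subseteq A$ be a finite set of self-adjoint contractions and $\e>0$. There are a finite-dimensional $C^*$-algebra $F$, c.p.c.\ order zero maps $\phi_i=h_i\pi_i\colon F\to A$, positive elements $a_i\in A+\C1$ and convex weights $\lambda_i$, for $i=1,\dots,N$, such that:
\begin{enumerate}[(i)]
\item $\sum_i\lambda_i\tau(a_i)\leq\e$;
\item $1-h_i^2\leq a_i$ for each $i$;
\item for each $i$ and $x\in\F$, some self-adjoint $y\in\pi_i(F)$ satisfies $(x-y)^2\leq a_i$.
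\end{enumerate}
\end{lemma}

\begin{proof}
Put $\e_0=\e/(4+6|\F|)$. By Dini's theorem there is a positive contraction $e\in A$ with $\tau(e)\geq1-\e_0$. Apply Theorem~\ref{T:HKW} to $\{e\}\cup\{x,x^2:x\in\F\}$ and $\e_0$, and set
\begin{equation}
a_i\coloneqq2(1-h_i)+2\sum_{x\in\F}(x-\phi_i\psi(x))^2.
\end{equation}
Then (ii) is clear. For (iii), take $y=\pi_i\psi(x)$. Since $x-y=(x-\phi_i\psi(x))-(1-h_i)y$, we have
\begin{equation}
(x-y)^2\leq2(x-\phi_i\psi(x))^2+2(1-h_i)^2\leq a_i.
\end{equation}
Finally, $\sum_i\lambda_i\tau(1-h_i)\leq1-\tau(\phi\psi(e))\leq2\e_0$, and the Kadison--Schwarz inequality for the maps $\phi_i\psi$ gives
\begin{equation}
\sum_i\lambda_i(x-\phi_i\psi(x))^2\leq x^2-x\,\phi\psi(x)-\phi\psi(x)\,x+\phi\psi(x^2)\leq3\e_01
\end{equation}
for $x\in\F$. These two estimates give (i).
\end{proof}

\subsection{One tile}
The next lemma places a tile where a cost $r+s$ is at most $1$ on average. The two parts of the cost are charged differently: $s$ by its trace, and $r$ only by its rank, as long as $r$ almost commutes with the model.

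\begin{lemma}\label{L:Tile}
Let $\phi=h\pi\colon F\to A$ be a c.p.c.\ order zero map with $F$ finite-dimensional. Let $r\in A_+$, $s\in(A+\C1)_+$, $\mu\in[0,1]$ and $\e>0$. Then there is a c.p.c.\ order zero map $\theta\colon M_n\to A\cap\pi(F)'$ such that $p\coloneqq\theta(1)$ satisfies:
\begin{enumerate}[(i)]
\item $\tau(p(r+s))\leq\tau(p)$;
\item $\tau(p)\leq\mu$ and $d_\tau(p)\leq\tau(p)+\e$;
\item $\tau(p)\geq\mu\big(1-d_\tau(r)-\tau(s)-2\tau(1-h^2)-\max_{v\in U(F)}\|[\phi(v),r]\|_{1,\tau}\big)-\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\overline{hAh}$ and $C=B\cap\pi(F)'$. Using Haar measure on the unitary group $U(F)$, define
\begin{equation}
z\coloneqq\int_{U(F)}\phi(v)(1-r-s)\phi(v)^*\,dv\quad\text{and}\quad b\coloneqq hz_+h.
\end{equation}
The element $z$ is the average of $h(1-r-s)h$ under conjugation by $\pi(U(F))$. So $z$ is a self-adjoint element of $C$ with $z\leq1$, the element $b$ is a positive contraction in $C$, and
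\begin{equation}\label{E:Average}
\tau(hch(1-r-s))=\tau(cz),\quad c\in C.
\end{equation}

Write $F=\bigoplus_kM_{m_k}$, and let $f_k$ be the image under $\pi$ of a minimal projection in the $k$-th summand. The map $c\mapsto(f_kc)_k$ is an isomorphism from $C$ onto $\bigoplus_kf_kBf_k$, and each $f_kBf_k$ is hereditary in $A$. For $c\in C_+$ we have $\tau(c)=\sum_km_k\tau(f_kc)$, and likewise for $d_\tau$. Apply tracial divisibility to each $\mu f_kb$ with tolerance $\e/\sum_km_k$, and take the direct sum. This gives a c.p.c.\ order zero map $\theta\colon M_n\to\overline{bCb}$ such that $p=\theta(1)$ satisfies
\begin{equation}\label{E:TileSize}
\mu\tau(b)-\e\leq\tau(p)\leq d_\tau(p)\leq\mu\tau(b).
\end{equation}
In particular (ii) holds.

For $d\in C_+$, taking $c=z_+hdhz_+$ in \eqref{E:Average} gives
\begin{equation}
\tau(bdb(1-r-s))=\tau(hdh\,z_+^3)\geq0.
\end{equation}
As $p$ is a norm limit of such elements $bdb$, this proves (i).

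For (iii), let $q\in A^{**}$ be the complement of the support projection of $r$, so that $qr=0$ and $\tau(q)=1-d_\tau(r)$. For $v\in U(F)$,
\begin{equation}
\begin{split}
\tau\big(q\phi(v)(1-r-s)\phi(v)^*\big)
&=\tau(qh^2)-\tau\big(q[\phi(v),r]\phi(v)^*\big)-\tau\big(q\phi(v)s\phi(v)^*\big)\\
&\geq1-d_\tau(r)-\tau(1-h^2)-\|[\phi(v),r]\|_{1,\tau}-\tau(s).
\end{split}
\end{equation}
Integrating over $v$ bounds $\tau(qz)$ from below. Since $0\leq z_+\leq1$, we also have
\begin{equation}
\tau(b)\geq\tau(z_+)-\tau(1-h^2)\geq\tau(qz)-\tau(1-h^2).
\end{equation}
Now (iii) follows from \eqref{E:TileSize}.
\end{proof}

\subsection{Adding up the tiles}
Fix $\eta\in(0,1/2)$, the permitted proportion of overlap. Only three properties of a sum of tiles need to be carried from one round to the next.

\begin{definition}
Let $\F\subseteq A$ be a finite set of self-adjoint contractions and $\delta>0$. An \emph{$(\F,\delta)$-packing} is a completely positive map $\Phi\colon M_n\to A$ such that, with $P=\Phi(1)$, the following hold for all $\tau\in T(A)$, $u\in U(M_n)$ and $x\in\F$:
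\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} $\|[\Phi(u),x]\|_{1,\tau}\leq\delta$;
\item\label{P2} $d_\tau(P)\leq\tau(P)+\delta$;
\item\label{P3} $\big|\,\|\Phi(u)\|_{2,\tau}^2-\tau(P)\big|\leq2\eta\tau(P)+\delta$.
\end{enumerate}
Its \emph{size} is $\min_{\tau\in T(A)}\tau(P)$. No bound on $\|P\|$ is required.
\end{definition}

\begin{proposition}\label{P:Packing}
For all $\F$ and $\delta$ there is an $(\F,\delta)$-packing of size at least $1-\eta$.
\end{proposition}

\begin{proof}
Call $t\geq0$ \emph{attainable} if there are $(\F,\delta)$-packings of size at least $t$ for all $\F$ and $\delta$. The zero map shows that $0$ is attainable. Put $\gamma=\eta^2/4$. It suffices to show that if $t\leq1-\eta$ is attainable, then so is $t+\gamma\eta/2$.

Fix $\F$ and $\delta$, and put $\kappa=\min\{\delta/2,\gamma\eta/24\}$. Take $F$, $\phi_i=h_i\pi_i$, $a_i$ and $\lambda_i$, for $i=1,\dots,N$, from Lemma~\ref{L:Average} applied to $\F$ and $\kappa^3$. Having fixed these, choose an $(\F,\kappa)$-packing $\Phi_0$ of size at least $t$ for which $P_0=\Phi_0(1)$ also satisfies
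\begin{equation}\label{E:OldCentral}
\|[\phi_i(v),P_0]\|_{1,\tau}\leq\eta\kappa,\quad v\in U(F),\ i=1,\dots,N.
\end{equation}
This is possible because $t$ is attainable: enlarge $\F$ so that its span contains every $\phi_i(F)$, reduce the tolerance, and use \ref{P1} with $u=1$.

We construct tiles $\theta_1,\dots,\theta_N$ in turn, writing
\begin{equation}
p_i=\theta_i(1),\qquad\Phi_i=\Phi_0+\theta_1+\dots+\theta_i,\qquad P_i=\Phi_i(1).
\end{equation}
The tile $\theta_i$ is given by Lemma~\ref{L:Tile} for $\phi_i$, with
\begin{equation}
r=\frac{P_0}{\eta},\qquad s=\frac{p_1+\dots+p_{i-1}}{\eta}+\frac{a_i}{\kappa^2},\qquad\mu=\gamma\lambda_i,\qquad\e=\frac{\kappa}{N}.
\end{equation}
Here $r+s=P_{i-1}/\eta+a_i/\kappa^2$, so parts (i) and (ii) of that lemma give
\begin{gather}
\tau(p_iP_{i-1})\leq\eta\tau(p_i),\qquad\tau(p_ia_i)\leq\kappa^2\tau(p_i),\label{E:Costs}\\
\sum_{j=1}^N\tau(p_j)\leq\gamma,\qquad d_\tau(p_i)\leq\tau(p_i)+\frac{\kappa}{N}.\label{E:Sizes}
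\end{gather}
We check that $\Phi_N$ is an $(\F,2\kappa)$-packing of size at least $t+\gamma\eta/2$. Let $u\in U(M_n)$.

\emph{Commutators.} Given $x\in\F$ and $i$, take $y\in\pi_i(F)$ as in Lemma~\ref{L:Average}(iii). It commutes with $\theta_i(u)$, so \eqref{E:Commutator} and \eqref{E:Costs} give
\begin{equation}
\|[\theta_i(u),x]\|_{1,\tau}=\|[\theta_i(u),x-y]\|_{1,\tau}\leq2\tau(p_i)^{1/2}\tau(p_ia_i)^{1/2}\leq2\kappa\tau(p_i).
\end{equation}
By the triangle inequality, $\|[\Phi_N(u),x]\|_{1,\tau}\leq\kappa+2\kappa\gamma\leq2\kappa$. This is \ref{P1}.

\emph{Rank.} Subadditivity of $d_\tau$, \ref{P2} for $\Phi_0$, and \eqref{E:Sizes} give $d_\tau(P_N)\leq\tau(P_N)+2\kappa$. This is \ref{P2}.

\emph{Overlap.} As $\theta_i$ has order zero, $\theta_i(u)^*\theta_i(u)=p_i^2$. Therefore
\begin{equation}\label{E:Increment}
\|\Phi_i(u)\|_{2,\tau}^2-\|\Phi_{i-1}(u)\|_{2,\tau}^2=\tau(p_i^2)+2\operatorname{Re}\tau\big(\theta_i(u)^*\Phi_{i-1}(u)\big).
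\end{equation}
The last term has modulus at most $2\eta\tau(p_i)$, by \eqref{E:Cross} and \eqref{E:Costs}. Also
\begin{equation}
0\leq\tau(p_i-p_i^2)\leq d_\tau(p_i)-\tau(p_i)\leq\kappa/N.
\end{equation}
So \eqref{E:Increment} is within $2\eta\tau(p_i)+\kappa/N$ of $\tau(p_i)$. Summing over $i$ and using \ref{P3} for $\Phi_0$ proves \ref{P3} for $\Phi_N$.

\emph{Size.} By Lemma~\ref{L:Tile}(iii), Lemma~\ref{L:Average}(ii), \eqref{E:OldCentral} and \eqref{E:Sizes},
\begin{equation}
\tau(p_i)\geq\gamma\lambda_i\Big(1-d_\tau(P_0)-\frac{\gamma}{\eta}-(\kappa^{-2}+2)\tau(a_i)-\kappa\Big)-\frac{\kappa}{N}.
\end{equation}
Sum over $i$, using $\sum_i\lambda_i\tau(a_i)\leq\kappa^3$, $d_\tau(P_0)\leq\tau(P_0)+\kappa$ and $\gamma/\eta=\eta/4$. Since $\tau(P_0)\geq t$ and $1-t\geq\eta$, we obtain
\begin{equation}
\begin{split}
\tau(P_N)&\geq(1-\gamma)\tau(P_0)+\gamma(1-\eta/4)-6\kappa\\
&\geq t+\gamma(1-t-\eta/4)-6\kappa\\
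&\geq t+\tfrac34\gamma\eta-6\kappa.
\end{split}
\end{equation}
This is at least $t+\gamma\eta/2$ by the choice of $\kappa$.
\end{proof}

\subsection{The uniform McDuff property}
It remains to make the packings contractive and pass to the limit.

\begin{proof}[Proof of Theorem~\ref{T:McDuff}]
Let $(\F_m)$ be an increasing sequence of finite sets of self-adjoint contractions whose union has dense span in $A$. For $m\geq3$, apply Proposition~\ref{P:Packing} to $\F_m$ with $\eta=\delta=1/m$. Call the resulting map $\Phi_m$ and put $P_m=\Phi_m(1)$. Then $(1-2/m)\tau(P_m)\geq1-3/m$. Using \ref{P3}, first for $u\in U(M_n)$ and then for the unit, we get
\begin{align}
\|\Phi_m(u)\|_{2,\tau}^2&\geq(1-2/m)\tau(P_m)-1/m\geq1-4/m,\label{E:Unitary}\\
\|P_m-1\|_{2,\tau}^2&\leq1+1/m-(1-2/m)\tau(P_m)\leq4/m.\label{E:Unital}
\end{align}

Let $g(t)=\max\{1,t\}^{-1/2}$ and define $\Psi_m\coloneqq g(P_m)\Phi_m(\cdot)g(P_m)$. This is a c.p.c.\ map into $A$, since $\Psi_m(1)=Q_m\coloneqq\min\{P_m,1\}$. If $\Phi_m(u)=P_m^{1/2}wP_m^{1/2}$ as in \eqref{E:Factor}, then $\Psi_m(u)=Q_m^{1/2}wQ_m^{1/2}$. As $(P_m^{1/2}-Q_m^{1/2})^2\leq|P_m-1|$, H\"older's inequality gives
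\begin{equation}\label{E:Truncate}
\begin{split}
\|\Phi_m(u)-\Psi_m(u)\|_{2,\tau}&\leq2\|P_m^{1/2}\|_{4,\tau}\|P_m^{1/2}-Q_m^{1/2}\|_{4,\tau}\\
&\leq2\|P_m\|_{2,\tau}^{1/2}\|P_m-1\|_{2,\tau}^{1/2}.
\end{split}
\end{equation}
By \eqref{E:Unital}, this tends to zero uniformly in $\tau$.

Let $\Psi\colon M_n\to A^\omega$ be the c.p.c.\ map induced by $(\Psi_m)$. It is unital by \eqref{E:Unital} and \eqref{E:Truncate}. For $x\in\bigcup_k\F_k$, \ref{P1} and \eqref{E:Truncate} give
\begin{equation}
\|[\Psi_m(u),x]\|_{2,\tau}^2\leq2\|[\Psi_m(u),x]\|_{1,\tau}\longrightarrow0
\end{equation}
uniformly in $\tau$, so $\Psi$ takes values in $A^\omega\cap A'$. By \eqref{E:Unitary} and \eqref{E:Truncate}, the traces of the positive contractions $1-\Psi_m(u)^*\Psi_m(u)$ tend uniformly to zero. Thus $\Psi(u)^*\Psi(u)=1$ for every unitary $u$. Applying this to $u$ and $u^*$ puts every unitary in the multiplicative domain of $\Psi$. Hence $\Psi$ is a unital $^*$-homomorphism.
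\end{proof}

\section{The structure theorem for simple nuclear \cstar-algebras}\label{S:Structure}

We now obtain the hypotheses of Theorem~\ref{T:McDuff} from almost unperforation. The first step is the rank approximation of \cite{Thiel,OAI:Cuntz,OAI:Gamma}, which needs no comparison.

\begin{lemma}\label{L:Ranks}
Let $A$ be simple and non-elementary, let $b\in A\otimes\K$ be a non-zero cut-down, and let $0\leq\alpha<\beta$. There is a positive contraction $e\in A\otimes\K$ with
\begin{equation}
\alpha\tau(b)\leq\tau(e)\leq d_\tau(e)\leq\beta\tau(b),\quad\tau\in\widetilde T(A).
\end{equation}
\end{lemma}

\begin{proof}
The element $(b-\|b\|/2)_+$ is non-zero and has rank at most $2\tau(b)/\|b\|$. Applying \ref{C:Glimm} to it with $m$ large gives a non-zero positive $g$ such that $d_\tau(g)\leq(\beta-\alpha)\tau(b)$ for all $\tau$. By \ref{C:Full}, write $\beta b=\sum_jx_j^*gx_j$, and put $c\coloneqq\sum_jg^{1/2}x_jx_j^*g^{1/2}$. Then
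\begin{equation}
\tau(c)=\beta\tau(b)\quad\text{and}\quad d_\tau(c)\leq d_\tau(g)\leq(\beta-\alpha)\tau(b).
\end{equation}
Let $f_k(t)=\min\{1,(t-k)_+\}$ and $e\coloneqq\bigoplus_{k\geq1}f_k(c)$, where only finitely many summands are non-zero. For $t>0$,
\begin{equation}
t-1\leq\sum_{k\geq1}f_k(t)\leq\#\{k\geq1:f_k(t)>0\}\leq t.
\end{equation}
Integrate against the spectral distribution of $c$ on $(0,\infty)$ with respect to $\tau$, which has total mass $d_\tau(c)$. This gives $\tau(c)-d_\tau(c)\leq\tau(e)\leq d_\tau(e)\leq\tau(c)$, as required.
\end{proof}

In the next proposition, if $A$ is unital one can take $B=A$ and skip the first half of the proof.

\begin{proposition}\label{P:Reduction}
Let $A$ be simple, separable, nuclear and non-elementary, with $\Cu(A)$ almost unperforated and $\widetilde T(A)\neq\emptyset$. Then $A\otimes\K$ has a non-zero hereditary subalgebra $B$ such that all densely defined lower semicontinuous traces on $B$ are bounded, $T(B)$ is non-empty and compact, and $B$ is tracially divisible.
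\end{proposition}

\begin{proof}
\emph{The trace space.} Fix a non-zero cut-down $b_0$. Lemma~\ref{L:Ranks} provides positive contractions $e_m$, for $m\geq1$, with
\begin{equation}
(1-4^{-m})\tau(b_0)\leq\tau(e_m)\leq d_\tau(e_m)\leq(1-\tfrac12\cdot4^{-m})\tau(b_0),\quad\tau\in\widetilde T(A).
\end{equation}
Their ranks increase strictly, so $([e_m])$ is increasing by \ref{C:Comparison}. By \ref{C:Sup} it has a supremum $[e]$, and $d_\tau(e)=\tau(b_0)$. Put $B=\her(e)$.

As $B$ is full and hereditary, its non-zero densely defined lower semicontinuous traces are exactly the restrictions of the traces in $\widetilde T(A)$. They are bounded, since $\|\tau|_B\|=d_\tau(e)=\tau(b_0)$. Thus $T(B)$ is identified with the non-empty set $\{\tau\in\widetilde T(A):\tau(b_0)=1\}$. By \ref{C:Rordam} there is $x_m$ with $x_m^*x_m=(e_m-4^{-m})_+$ and $x_mx_m^*\in B$. The positive contraction $x_mx_m^*$ has trace at least $1-2\cdot4^{-m}$ throughout $T(B)$. So weak$^*$-limits of tracial states on $B$ have norm one, and $T(B)$ is compact.

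\emph{Divisibility.} Let $a\in B$ be a positive contraction, $n\in\N$ and $0<\e<1/3$. We verify \eqref{E:Divisible} for $a$ with tolerance $4\e$. Put $b=(a-\e)_+$. If $b=0$, take $\theta=0$. Otherwise Lemma~\ref{L:Ranks} gives a positive contraction $f$ with
\begin{equation}
(1-2\e)\tau(b)\leq n\tau(f)\leq nd_\tau(f)\leq(1-\e)\tau(b)<d_\tau(a),\quad\tau\in\widetilde T(A).
\end{equation}
By \ref{C:Comparison}, $f\otimes1_n\precsim a$. By \ref{C:Rordam}, there is a row $x\in M_{1,n}(A\otimes\K)$ with $x^*x=(f-\e)_+\otimes1_n$ and $xx^*\in\overline{aBa}$. Define a c.p.c.\ map $\theta\colon M_n\to\overline{aBa}$ by $\theta(y)=x(1\otimes y)x^*$. It has order zero because $x^*x$ commutes with $1\otimes M_n$. For $\tau\in T(B)$ we have $d_\tau(\theta(1))\leq nd_\tau(f)\leq\tau(a)$, and
\begin{equation}
\tau(\theta(1))\geq n\tau(f)-\e nd_\tau(f)\geq(1-3\e)\tau(b)\geq\tau(a)-4\e.\qedhere
\end{equation}
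\end{proof}

The theorems from the introduction now follow.

\begin{proof}[Proof of Theorem~\ref{Intro:ZStable}]
Let $A$ be simple, separable, nuclear and non-elementary, with $\Cu(A)$ almost unperforated.

If $\widetilde T(A)=\emptyset$, then all non-zero positive elements of $A$ are Cuntz equivalent by \ref{C:Comparison}, so $A$ is purely infinite. Kirchberg's absorption theorem gives $A\cong A\otimes\mathcal O_\infty$ (\cite[Theorem 7.2.6]{RordamBook}). As $\mathcal O_\infty$ is $\Z$-stable (\cite{JS}), so is $A$.

Otherwise take $B$ from Proposition~\ref{P:Reduction}. It is stably isomorphic to $A$ by Brown's theorem (\cite[Theorem 2.8]{Brown}). Hence it is simple, separable, nuclear and non-elementary, with almost unperforated Cuntz semigroup. It is uniformly McDuff by Theorem~\ref{T:McDuff}, and so $\Z$-stable by Theorem~\ref{T:MS}. Stable isomorphism preserves $\Z$-stability (\cite[Section 3]{TW}), so $A$ is $\Z$-stable.

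For the last assertion, an elementary algebra has Cuntz semigroup $\{0,1,2,\dots,\infty\}$, in which $1$ is not almost divisible. So simple pure algebras are non-elementary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Intro:Structure}]
The implications (i$'$)$\Rightarrow$(i) and (iii$'$)$\Rightarrow$(iii) are trivial. The implication (i)$\Rightarrow$(ii) is the main result of \cite{Winter,Tikuisis}, and (ii)$\Rightarrow$(i$'$) is the main result of \cite{CETWW,CE}. For (ii)$\Rightarrow$(iii$'$), see \cite{Rordam04} and \cite[Section 7.3]{APT}. Finally, (iii)$\Rightarrow$(ii) is Theorem~\ref{Intro:ZStable}.
\end{proof}

\end{document}
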